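\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\ }

\title[Non-Flat Graphical One-Phase Free Boundaries]{Non-Flat Graphical Solutions to the\\ One-Phase Free Boundary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

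\begin{document}

\begin{abstract}
We construct a solution to the classical one-phase problem in $\R^8$ whose free boundary is the graph of a non-affine analytic function on $\R^7$, and we determine its growth. This is the free boundary counterpart of the minimal graph of Bombieri--De Giorgi--Giusti. It shows that the Bernstein theorem of Engelstein--Fern\'andez-Real--Yu, now known up to dimension seven, fails in every higher dimension.

We also remove the continuity assumption from that theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns entire viscosity solutions to the \textit{classical one-phase problem},
\begin{equation}\label{eq:op}
\left\{
\begin{array}{rcll}
u&\ge&0&\quad\text{in }\R^n,\\
\Delta u&=&0&\quad\text{in }\{u>0\},\\
|\nabla u|&=&1&\quad\text{on }\partial\{u>0\},
\end{array}
\right.
\end{equation}
which describes critical points of the \textit{Alt--Caffarelli functional} \cite{AC81},
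\begin{equation}\label{eq:J}
\J_D(v)=\int_D|\nabla v|^2+|\{v>0\}\cap D|,\qquad 0\le v\in H^1(D).
\end{equation}
We consider solutions whose \textit{contact set} is a subgraph, that is,
\begin{equation}\label{eq:graph}
\Lambda(u):=\{u=0\}=\{(x',x_n):x_n\le f(x')\}\quad\text{for some }f:\R^{n-1}\to\R.
\end{equation}
The Bernstein problem for \eqref{eq:op} asks whether such a solution has to be a \textit{half-plane solution}, meaning $(x_n)_+$ up to a rigid motion.

Let $n^*_{\rm local}$ be the largest dimension in which all nonzero homogeneous minimizers of \eqref{eq:J} are half-plane solutions. Engelstein--Fern\'andez-Real--Yu \cite[Theorem 1.1]{EFY23} gave a positive answer when $f$ is continuous and $n\le n^*_{\rm local}+1$. The bounds $4\le n^*_{\rm local}\le6$ come from \cite{CJK04,JS15,DJ09}, and the recent preprint \cite{OAI26} proves that $n^*_{\rm local}=6$. The theorem of \cite{EFY23} therefore covers $n\le7$. Related rigidity results concern monotone minimizers \cite{ELZ26} and classical stable solutions up to dimension six \cite{CFFS26,FS26,LZ26}. See \cite{Fer26} for a survey.

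In the opposite direction, De Silva \cite{DeS09} and De Silva--Jerison \cite{DJ11} developed the local theory of free boundary graphs with the aim of finding an analogue of the entire minimal graph of Bombieri--De Giorgi--Giusti \cite{BDG69}. An example in $\R^8$ is predicted in \cite{DJ11}, and the question is raised again in \cite{EFY23}. To our knowledge, no example was known in any dimension.

\subsection{A non-flat graph in dimension eight}
For $x\in\R^7=\R^3\times\R^4$, let $a$ and $b$ be the lengths of the components of $x$ in $\R^3$ and $\R^4$. Our main result is the following:

\begin{thm}\label{thm:main}
There is a classical solution $u=u(x,y)$ to \eqref{eq:op} in $\R^8=\R^7\times\R$ such that
\[
\{u>0\}=\{y>f(x)\}
\]
for a real analytic function $f:\R^7\to\R$ that is not affine. The solution is a global minimizer of \eqref{eq:J}, and $\partial_yu>0$ in $\{u>0\}$.

Moreover, there is $\gamma\in(\frac32,\frac{17}{10})$ such that, locally uniformly as $R\to\infty$,
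\begin{equation}\label{eq:asym}
\frac{u(Rx,Ry)}{R}\to\frac1{\sqrt5}\Big(a-\frac{b^2}{4a}\Big)_+
\qquad\text{and}\qquad
\frac{f(Rx)}{R^{1+\gamma}}\to f_\infty(x).
\end{equation}
Here $f_\infty$ is continuous, homogeneous of degree $1+\gamma$, negative in $\{b<2a\}$, and positive in $\{b>2a\}$.
\end{thm}

\begin{rem}
The cone in \eqref{eq:asym} belongs to the family of $O(7-k)\times O(k)$-invariant solutions introduced by Hong \cite{Hon15}, with $k=4$. The case $k=1$ is the minimizing cone of \cite{DJ09}. Firester--Tsiamis--Wang \cite{FTW26} proved that all these cones minimize from below, and that they are minimizers for $k\le2$. The case $k=4$ is left open there. By \eqref{eq:asym}, this cone is a minimizer too.
\end{rem}

\subsection{Graphs with no regularity}
Continuity of $f$ is used in \cite{EFY23} to separate the free boundary from its vertical translates, and \cite[Remark 1.3]{EFY23} leaves open how far it can be weakened. We show that it is enough for $f$ to be finite:

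\begin{thm}\label{thm:nocont}
Let $n\ge2$, and let $u$ be a viscosity solution to \eqref{eq:op} satisfying \eqref{eq:graph} for an arbitrary function $f:\R^{n-1}\to\R$.

Then $u$ is a global minimizer of \eqref{eq:J} and $f$ is real analytic. If $n\le n^*_{\rm local}+1$, then $u$ is a half-plane solution.
\end{thm}

Adding dummy variables to the solution in Theorem~\ref{thm:main}, we obtain the full answer to the Bernstein problem:

\begin{cor}\label{cor:sharp}
Let $n\ge2$. All viscosity solutions to \eqref{eq:op} satisfying \eqref{eq:graph} are half-plane solutions if and only if $n\le7$.
\end{cor}

\begin{rem}
The preprint \cite{OAI26} is used only for the cases $n=6,7$ of Corollary~\ref{cor:sharp}. Theorems~\ref{thm:main} and~\ref{thm:nocont} do not depend on it. We do not treat the thin one-phase problem, which is also studied in \cite{EFY23}.
\end{rem}

\subsection{Ideas of the construction}
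As in \cite{BDG69}, we trap a solution between global barriers. The guiding picture is that of Simon \cite{Sim89} and Mooney--Yang \cite{MY24}: horizontal slices of the solution should resemble the leaves of the foliation around a minimizing cone. For the one-phase problem, such foliations were constructed in \cite{DJS22,ESV22}.

Accordingly, we look for a solution close to $(U+y\phi)_+$, where $U_+$ is the cone and $\phi\sim|x|^{-\gamma}$ is its positive Jacobi field. This approximation breaks down when $|x|\lesssim|y|^{1/(1+\gamma)}$. In that region we use dilations of strict barriers in $\R^7$ that approach the cone like $|x|^{-\alpha}$, with $\alpha<5-\gamma$. Letting the dilation vary creates an error far from the $y$-axis, and we can absorb this error if
\[
\alpha>1+\gamma+1/\gamma .
\]
Such an $\alpha$ exists only if $\gamma<1+1/\sqrt2=1.707\ldots$, and the cone in \eqref{eq:asym} meets this requirement.

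It remains to find the barriers in $\R^7$. The subsolution is of the type used in \cite{DJ09,FTW26}. The supersolution is harder, because its free boundary must close up around the vertex. We obtain it by truncating the expansion of the cone in oblate spheroidal coordinates and adding one harmonic term. All the resulting inequalities are checked by hand.

\subsection{Structure of the paper}
Section~\ref{sec:2} contains the results we quote and some comparison principles. Theorem~\ref{thm:nocont} is proved in Section~\ref{sec:3}. Sections~\ref{sec:4} and~\ref{sec:5} construct the barriers in $\R^7$ and in $\R^8$. In Section~\ref{sec:6} we prove Theorem~\ref{thm:main}.

\section{Preliminaries and notations}\label{sec:2}

We write $v_+=\max\{v,0\}$, and $\supp v=\overline{\{v>0\}}$ for $v\ge0$. Throughout, $D$ is a bounded convex open set.

Viscosity solutions are understood as in \cite[Definition 2.2]{EFY23}. They are continuous and harmonic where positive. At a free boundary point, they cannot be touched from below by a classical subsolution with slope larger than $1$, nor from above by a classical supersolution with slope smaller than $1$. A \textit{minimizer in $D$} minimizes $\J_D$ among nonnegative functions with the same trace, and a \textit{global minimizer} is a minimizer in every ball.

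We use the following standard facts, see \cite{AC81,Vel23}. Minimizers are subharmonic viscosity solutions. They are nondegenerate: $\sup_{B_r(x)}w\ge c_nr$ if $x\in\supp w$ and $B_r(x)\subset D$. A locally bounded sequence of minimizers has a subsequence that converges locally uniformly, and the limit is a minimizer in each compactly contained ball. A global minimizer that vanishes somewhere is globally Lipschitz. A global minimizer that is independent of one variable is a global minimizer in the remaining ones. Finally, minimizers in $D$ with Lipschitz boundary data exist and belong to $C(\overline D)$, see \cite{FG24}.

The regularity of graphs comes from \cite[Theorem 1.1]{DJ11}, with analyticity given by \cite{KN77}:

\begin{thm}\label{thm:DJ}
Let $u$ be a minimizer in $B_1'\times(-L,L)\subset\R^{n-1}\times\R$, nondecreasing in $x_n$, which is positive near the top of the cylinder and zero near its bottom. Then the free boundary is the graph of a real analytic function on $B_1'$.
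\end{thm}

The following two classes of functions will be compared with minimizers.

\begin{defi}\label{def:barrier}
Let $v\ge0$ be continuous in $\R^n$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item We call $v$ an \textit{upper barrier} if it is superharmonic in $\{v>0\}$ and, at each $x_\circ\in\partial\{v>0\}$,
\begin{equation}\label{eq:up}
v(x)\le\big(q\,\nu\cdot(x-x_\circ)+o(|x-x_\circ|)\big)_+\quad\text{for some }0<q<1,\ |\nu|=1.
\end{equation}
\item We call $v$ a \textit{lower barrier} if it is subharmonic in $\{v>0\}$ and, at each $x_\circ\in\partial\{v>0\}$,
\begin{equation}\label{eq:low}
v(x)\ge q\,\nu\cdot(x-x_\circ)+o(|x-x_\circ|)\quad\text{for some }q>1,\ |\nu|=1.
\end{equation}
\end{enumerate}
\end{defi}

In this language, Lemmas 2.4 and 3.3 of \cite{EFY23} give the next statement. Its first part goes back to Caffarelli, see \cite{CS05}.

\begin{lem}\label{lem:EFY}
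Let $u$ be a viscosity solution to \eqref{eq:op}.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item For $0<\delta<1$, the function $(1-\delta)\inf_{B_\delta(x)}u$ is an upper barrier, and $(1+\delta)\sup_{B_\delta(x)}u$ is a lower barrier.
\item If $\Lambda(u)\subset\Lambda(u)+\tau\be_n$ for all $\tau>0$, then $u$ is nondecreasing in $x_n$.
\end{enumerate}
\end{lem}

The remaining lemmas of this section are variants of known comparison principles (compare \cite{CS05,DJS22,FY23,FG24}). We prove them in the form we need.

\begin{lem}\label{lem:order}
Let $w_1,w_2\in C(\overline D)$ be minimizers in $D$, with $w_1<w_2$ on $\partial D\cap\{w_1>0\}$. Then $w_1\le w_2$ in $D$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{eq:lattice}
\J_D(\min\{w_1,w_2\})+\J_D(\max\{w_1,w_2\})=\J_D(w_1)+\J_D(w_2),
\end{equation}
so $\max\{w_1,w_2\}$ is a minimizer. Hence $(w_2-w_1)_+$ is harmonic in each component $A$ of $\{w_1>0\}\cap D$. By the maximum principle, $\partial A$ contains a point of $\partial D$ where $w_1>0$. Thus $(w_2-w_1)_+$ is positive somewhere in $A$, and therefore everywhere in $A$.
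\end{proof}

\begin{lem}\label{lem:touch}
Let $w\in C(\overline D)$ be a minimizer in $D$, and let $x_\circ\in\overline D$ with $w(x_\circ)=0$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item If $x_\circ\notin\supp(w|_{\partial D})$ and $w$ satisfies \eqref{eq:up} in $\overline D$, then $x_\circ\notin\supp w$.
\item If $x_\circ\in D$, then $w$ does not satisfy \eqref{eq:low}.
\end{enumerate}
\end{lem}

\begin{proof}
Assume $x_\circ=0$ and $\nu=\be_n$. Extend $w$ by zero outside $D$, and replace it by $w(rx)/r$ with $r$ small. For smooth $\varphi$ and $0\le v\in H^1(B_1)$,
\[
\J_{B_1}(v)=\int_{\{v>0\}\cap B_1}\big(|\nabla(v-\varphi)|^2+1-|\nabla\varphi|^2\big)+2\int_{B_1}\nabla v\cdot\nabla\varphi .
\]
Take $v=\min\{w,\varphi_+\}$ if $|\nabla\varphi|\le1$ in $B_1$, and $v=\max\{w,\varphi\}$ if $|\nabla\varphi|\ge1$ in $B_1$. In both cases the first integral is no larger for $v$ than for $w$. If $v$ is an admissible competitor, it follows that
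\begin{equation}\label{eq:calib}
\int_{B_1}(w-v)\Delta\varphi\ge0.
\end{equation}
Let $\zeta=|x'|^2-nx_n^2-\frac12$, so that $\Delta\zeta<0$, and $\zeta=\frac12-(n+1)x_n^2$ on $\partial B_1$. Fix $q'$ strictly between $q$ and $1$, and then $\eps>0$ small.

For (i), let $\varphi=q'x_n+\eps\zeta$. On $\partial B_1$ we have $qx_n<\varphi_+$, hence $w\le\varphi_+$ there for small $r$. So $v=\min\{w,\varphi_+\}$ is admissible; note that it vanishes wherever $w$ does. By \eqref{eq:calib}, $w\le\varphi_+$ in $B_1$, and $\varphi(0)<0$.

For (ii), suppose \eqref{eq:low} holds and let $\varphi=q'x_n-\eps\zeta$. On $\partial B_1$ we have $\varphi<(qx_n)_+$, hence $\varphi\le w$ there for small $r$. Now \eqref{eq:calib} gives $w(0)\ge\varphi(0)>0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:slide}
Let $w\in C(\overline D)$ be a minimizer in $D$, and let $v_s(x)$ be continuous in $(s,x)\in[s_0,s_1]\times\R^n$.
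\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item Suppose that each $v_s$ is an upper barrier with $w<v_s$ on $\supp(w|_{\partial D})$, and that $w<v_{s_1}$ in $\overline D$. Then $w\le v_{s_0}$ in $D$.
\item Suppose that each $v_s$ is a lower barrier with $v_s<w$ on $\partial D\cap\supp v_s$, that $\{(s,x):x\in\supp v_s\}$ is closed, and that $\overline D\cap\supp v_{s_1}=\emptyset$. Then $v_{s_0}\le w$ in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The set of $s$ such that $w<v_s$ on $\supp w$ is open and contains $s_1$. We show that it is closed. At a limit value $s$ we have $w\le v_s$. Suppose equality holds at $x_\circ\in\supp w$. Then $x_\circ\notin\supp(w|_{\partial D})$, and Lemma~\ref{lem:touch}(i) excludes $w(x_\circ)=0$. So every such contact point lies in $\{w>0\}\cap D$. By the strong maximum principle, $w=v_s$ on a whole component of this set. A boundary point of that component is a contact point outside $\{w>0\}\cap D$, a contradiction.

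(ii) Argue in the same way with the set of $s$ such that $v_s<w$ on $\overline D\cap\supp v_s$. By the hypothesis on $\partial D$ and Lemma~\ref{lem:touch}(ii), every contact point lies in $\{v_s>0\}\cap D$. The strong maximum principle gives the same contradiction.
\end{proof}

\section{Graphical solutions are minimizers: arbitrary graphs}\label{sec:3}

In this section, $u$ and $f$ are as in Theorem~\ref{thm:nocont}. By Lemma~\ref{lem:EFY}(ii), $u$ is nondecreasing in $x_n$. The proof follows the sliding scheme of \cite[Section 3]{EFY23}, but we perturb the boundary data so that the free boundary does not need to be separated from its translates. We first need local bounds on $f$.

\begin{lem}\label{lem:bounded}
The function $f$ is locally bounded, and $\partial_nu>0$ in $\{u>0\}$.
\end{lem}

\begin{proof}
Since $\Lambda(u)$ is closed, $f$ is upper semicontinuous, and hence locally bounded above. The closed sets $\{f\ge-k\}$, $k\in\mathbb N$, cover $\R^{n-1}$. By Baire's theorem, one of them contains a ball $B'_\delta(x_\circ')$.

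Fix $R>\delta$ and $\eps>0$, and let $p=(x_\circ',-T)$. By Dini's theorem, $u(\cdot,x_n)\to0$ locally uniformly as $x_n\to-\infty$. So for large $T$ we have $u=0$ in $B_\delta(p)$ and $u\le\eps$ in $B_{2R}(p)$.

Let $s=\operatorname{dist}(p,\{u>0\})\ge\delta$, and suppose that $s\le R$. Let $h$ vanish in $\overline{B_s(p)}$, be harmonic in $B_{2R}(p)\setminus\overline{B_s(p)}$, and equal $\eps$ on $\partial B_{2R}(p)$. Since $u$ is subharmonic, $h$ touches $u$ from above at a free boundary point, with slope at most $C(n,\delta,R)\eps$. This is impossible for small $\eps$. Thus $u=0$ in $B_R(p)$, and $f\ge-T$ in $B_R'(x'_\circ)$.

Finally, $\{u>0\}$ is connected because $f$ is locally bounded above. In this set $\partial_nu$ is harmonic, nonnegative and not identically zero, hence positive.
\end{proof}

\begin{lem}\label{lem:sandwich}
For each ball $D$, there are minimizers $w^\pm$ in $D$ with $w^\pm=u$ on $\partial D$ and $w^-\le u\le w^+$ in $D$.
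\end{lem}

\begin{proof}
For $\eps>0$, let $w_\eps^\pm$ be a minimizer with boundary data $(u\pm\eps)_+$. For $s\ge0$, consider the barriers from Lemma~\ref{lem:EFY}(i),
\[
v_s(x)=(1-\delta)\inf_{B_\delta(x+s\be_n)}u,\qquad \tilde v_s(x)=(1+\delta)\sup_{B_\delta(x-s\be_n)}u .
\]
If $\delta$ is small, monotonicity gives $v_s>u-\eps$ and $\tilde v_s<u+\eps$ in $\overline D$ for all $s\ge0$.

For large $s$, Lemma~\ref{lem:bounded} shows that $\tilde v_s=0$ near $\overline D$, and that $v_s>0$ in $\overline D$. In particular $v_s$ is then superharmonic in $D$, and $v_s>w_\eps^-$ in $\overline D$ by the maximum principle. Lemma~\ref{lem:slide} now gives
\[
w_\eps^-\le v_0\le u\le\tilde v_0\le w_\eps^+\quad\text{in }D.
\]

Let $v\ge0$ be any competitor with trace $u$. The functions $(v-\eps)_+$ and $v+(\eps-\operatorname{dist}(\cdot,\partial D))_+$ are competitors for $w_\eps^-$ and $w_\eps^+$ respectively. Hence $\J_D(w_\eps^\pm)\le\J_D(v)+o(1)$ as $\eps\to0$. By lower semicontinuity, weak $H^1$ limits of $w_\eps^\pm$ have the required properties.
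\end{proof}

We can now conclude:

\begin{proof}[Proof of Theorem~\ref{thm:nocont}]
Let $w$ be a minimizer in a ball $D$ with boundary data $u$. Let $w_\tau^\pm$ be given by Lemma~\ref{lem:sandwich} for the translate $u_\tau=u(\cdot+\tau\be_n)$. Since $\partial_nu>0$ in $\{u>0\}$, Lemma~\ref{lem:order} gives
\[
u_{-\tau}\le w^+_{-\tau}\le w\le w^-_\tau\le u_\tau\quad\text{in }D,\quad\text{for all }\tau>0.
\]
Letting $\tau\to0$, we find $w=u$. So $u$ is a global minimizer. By Lemma~\ref{lem:bounded} and Theorem~\ref{thm:DJ}, $f$ is analytic. In particular it is continuous, and \cite[Theorem 1.1]{EFY23} gives the last assertion.
\end{proof}

\section{Barriers around the cone: dimension seven}\label{sec:4}

To avoid square roots, \textit{from now on we normalize the free boundary condition to $|\nabla u|^2=5$}. Thus $v$ is called a minimizer or a barrier when $v/\sqrt5$ is one in the sense of Section~\ref{sec:2}.

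\begin{defi}\label{def:strict}
A smooth, possibly sign-changing function $W$ is a \textit{strict supersolution} if
\[
\Delta W<0\ \text{ on }\{W\ge0\},\qquad 0<|\nabla W|^2<5\ \text{ on }\{W=0\}.
\]
It is a \textit{strict subsolution} if $\Delta W>0$ on $\{W\ge0\}$ and $|\nabla W|^2>5$ on $\{W=0\}$.

We write $v\prec w$ if $v<w_+$, that is, if $v<w$ on $\{v\ge0\}$.
\end{defi}

The positive part of a strict supersolution (subsolution) is an upper (lower) barrier. On compact sets, strictness is stable under small $C^2$ perturbations, and the relation $\prec$ between continuous functions is stable under small uniform perturbations.

\subsection{The linearized problem}
In $\R^7$ we set
\[
r=|x|,\qquad\omega=\frac ar,\qquad\omega_0=\frac1{\sqrt5},\qquad\mathcal C=\Big\{x\ne0:\omega\ge\frac25\Big\},
\]
and
\[
U=a-\frac{b^2}{4a}\quad\text{in }\mathcal C .
\]
On functions of $(a,b)$ we have $\Delta=\partial_a^2+\frac2a\partial_a+\partial_b^2+\frac3b\partial_b$. Hence $U$ is harmonic. It vanishes on $\Gamma=\{\omega=\omega_0\}$, and $|\nabla U|^2-5=-(4+\frac{b^2}{4a^2})\frac Ua$. Consequently, for any smooth $h$,
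\begin{equation}\label{eq:B}
|\nabla(U+h)|^2-5=\cB h+|\nabla h|^2\quad\text{on }\{U+h=0\},
\end{equation}
where
\[
\cB h:=\Big(4+\frac{b^2}{4a^2}\Big)\frac ha+2\nabla U\cdot\nabla h .
\]

Let $\cD g=(1-\omega^2)g''-4\omega g'$ and $\mu(\beta)=(\beta-1)(4-\beta)$. On $\Gamma$ we have $\nabla U\cdot\nabla a=2$ and $\nabla U\cdot\nabla r=0$. So for $h=a^{-1}r^{1-\beta}g(\omega)$,
\begin{equation}\label{eq:sep}
\Delta h=\frac{r^{-1-\beta}}a\big(\cD g-\mu(\beta)g\big),\qquad
\cB h=\frac{r^{1-\beta}}{a^2}\big(g+4\omega_0g'\big)\ \text{ on }\Gamma.
\end{equation}

\begin{lem}\label{lem:jacobi}
Let $\alpha=\frac{33}{10}$. There are $\gamma\in(\frac32,\frac{17}{10})$ and smooth positive functions $\phi,\psi$ of $(a,b)$ in $\mathcal C$, homogeneous of degrees $-\gamma$ and $-\alpha$, such that
\[
\Delta\phi=0,\quad\Delta\psi<0\quad\text{in }\mathcal C,\qquad\cB\phi=0,\quad\cB\psi<0\quad\text{on }\Gamma.
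\]
Moreover,
\begin{equation}\label{eq:exponents}
\alpha<1+2\gamma\qquad\text{and}\qquad\frac{1+\alpha}{1+\gamma}<\alpha-\gamma .
\end{equation}
\end{lem}

\begin{proof}
For $0<\mu\le2$, a smooth positive solution of $\cD g=\mu g$ on $[0,1]$ is
\[
g_\mu(\omega)=\sum_{k\ge0}A_k\Big(\frac{1-\omega}2\Big)^k,\qquad A_0=1,\quad A_{k+1}=\frac{k^2+3k+\mu}{(k+1)(k+2)}A_k.
\]
At $\omega_0$ we have $g_\mu+4\omega_0g_\mu'=1-S(\mu)$, where
\[
S(\mu)=\sum_{k\ge1}A_kE_k,\qquad E_k=\big((1+\sqrt5)k-1\big)\Big(\frac{1-\omega_0}2\Big)^k>0.
\]
The function $S$ is continuous and strictly increasing. For $\mu=\mu(\frac32)=\frac54$, we have $A_k\le\frac58$ for $k\ge1$. Since $\sum_{k\ge1}E_k=1.326\ldots<\frac85$, this gives $S(\frac54)<1$. For $\mu=\mu(\frac{17}{10})=\mu(\alpha)=1.61$, we have the lower bounds
\[
\begin{array}{c|ccccc}
k&1&2&3&4&5\\ \hline
A_k\ge&0.80&0.75&0.72&0.71&0.70\\
E_k\ge&0.618&0.418&0.183&0.069&0.024
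\end{array}
\]
and so $S(1.61)>1.005$. Hence $S(\mu(\gamma))=1$ for some $\gamma\in(\frac32,\frac{17}{10})$.

Choose $\mu'\in(\mu(\gamma),1.61)$. By \eqref{eq:sep}, we may take
\[
\phi=a^{-1}r^{1-\gamma}g_{\mu(\gamma)}(\omega),\qquad\psi=a^{-1}r^{1-\alpha}g_{\mu'}(\omega).
\]
The first inequality in \eqref{eq:exponents} is clear. The second is equivalent to $2.3\gamma-\gamma^2-1>0$, and this concave function is positive at both $\frac32$ and $\frac{17}{10}$.
\end{proof}

We extend $U$, $\phi$, $\psi$ to smooth homogeneous functions on $\R^7\setminus\{0\}$, with $U<0$ and $\phi,\psi>0$ outside $\mathcal C$. We set $U(0)=0$.

We also use the explicit function
\[
\psi_3=\frac1{ar(r+a)} .
\]
It corresponds to $\beta=3$ and $g=1/(1+\omega)$ in \eqref{eq:sep}, so that
\begin{equation}\label{eq:psi3}
\Delta\psi_3=0\ \text{ in }\{a>0\},\qquad\cB\psi_3=(2-\sqrt5)\frac{\psi_3}a<0\ \text{ on }\Gamma.
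\end{equation}

\subsection{Two explicit functions}
We start with the subsolution.

\begin{lem}\label{lem:sub}
The function $w^-=a-\frac{b^2}{4a}-\psi_3$ is harmonic in $\{a>0\}$, and $|\nabla w^-|^2>5$ on $\{w^-=0\}$.
\end{lem}

\begin{proof}
Write $w^-=(P-H)/a$, with $P=a^2-b^2/4$ and $H=1/(r(r+a))$. We have $|\nabla P|^2=5a^2-P$ and $-2\nabla P\cdot\nabla H=(5\omega^2+5\omega-2)H$. On $\{P=H\}$ we have $\omega>\omega_0$, and therefore
\[
a^2\big(|\nabla w^-|^2-5\big)=(5\omega^2+5\omega-3)H+|\nabla H|^2\ge(\sqrt5-2)H>0.\qedhere
\]
\end{proof}

For the supersolution, we use oblate spheroidal coordinates $\xi\ge0$, $\eta\in[0,1]$, given by
\[
a=\xi\eta,\qquad b^2=(1+\xi^2)(1-\eta^2).
\]
Equivalently, $\xi^2-\eta^2=r^2-1$ and $\xi^2+\eta^2=\sqrt{(r^2-1)^2+4a^2}$. In particular, $\xi^2$ and $\eta$ are smooth on $\{\eta>0\}=\R^7\setminus\{a=0,\ b\ge1\}$. We abbreviate
\[
z=\frac1{1+\xi^2}\in(0,1],\qquad t=\eta^2 .
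\]
In $\mathcal C$, the cone takes the form
\begin{equation}\label{eq:Usph}
4\eta\sqrt z\,U=(5t-1)\sqrt{1-z}-(1-t)\frac z{\sqrt{1-z}} .
\end{equation}
We expand to second order in $z$ and add one term. That is, we define
\begin{equation}\label{eq:N}
w^+=\frac N{4\eta\sqrt z},\qquad
N=(5t-1)\Big(1-\frac z2-\frac{z^2}8\Big)-(1-t)\Big(z+\frac{z^2}2\Big)+\frac{z^2}{1+\eta}.
\end{equation}

\begin{lem}\label{lem:super}
The function $w^+$ is smooth and superharmonic in $\{\eta>0\}$, and $0<|\nabla w^+|^2<5$ on $\{w^+=0\}$. Moreover, $w^+>U$ on $\{U\ge0\}$, and
\begin{equation}\label{eq:wasym}
w^+=U+\tfrac14\psi_3+O(r^{-5})\quad\text{as }r\to\infty\text{ in }\mathcal C,
\end{equation}
where the gradient of the error is $O(r^{-6})$.
\end{lem}

\begin{proof}
We regard $N$ as a function of $(z,\eta)$, and write $N=n_0+n_1z+dz^2$, with
\[
n_0=5t-1,\qquad n_1=-\frac{1+3t}2,\qquad d=\frac1{1+\eta}-\frac{t+3}8 .
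\]
Note that $d$ is decreasing in $\eta$ and $d(1)=0$, so $d\ge0$.

\step{Step 1: The Laplacian.}
With $\xi=\sinh p$ and $\eta=\cos q$, the Euclidean metric of the $(a,b)$-plane is $\xi^2+\eta^2$ times that of the $(p,q)$-plane, and
\[
(\xi^2+\eta^2)\Delta=\partial_p^2+(2\coth p+3\tanh p)\partial_p+\partial_q^2+(3\cot q-2\tan q)\partial_q .
\]
With $\cD$ acting in the variable $\eta$, this gives
\[
(\xi^2+\eta^2)\,\Delta\Big(\frac{z^{j/2}g(\eta)}\eta\Big)=\frac{z^{j/2}}\eta\big(\cD g-\mu(j)g-j(j-2)zg\big).
\]
We use this for $j=-1,1,3$, where $\mu(j)=-10,0,2$. Since $\cD n_0=-10n_0$, $\cD n_1=3n_0$ and $\cD d-2d=-n_1$, all terms but one cancel:
\[
(\xi^2+\eta^2)\Delta w^+=-\frac{3z^{5/2}d}{4\eta}\le0.
\]

\step{Step 2: Locating the zero set.}
The function $N$ is convex in $z$, with $N(0,\eta)=5t-1$ and $N(1,\eta)=\frac{27t-15}8+\frac1{1+\eta}$. Hence
\begin{equation}\label{eq:Nneg}
N\le(1-z)(5t-1)-\frac z5<0\qquad\text{if }\eta\le1/\sqrt5 .
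\end{equation}
Next,
\[
2N_z=-(1+3t-4zd),\qquad N_\eta=\eta(10-3z-z^2M),\qquad M:=\frac1{\eta(1+\eta)^2}+\frac14 .
\]
For $\eta\ge1/\sqrt5$ we have $d\le\frac3{10}$ and $M\le\frac43$, so $N_z<0<N_\eta$. Also, $N(1,\frac58)=\frac8{13}-\frac{285}{512}>0$. Thus on $\{N=0\}$ we have $\nabla w^+\ne0$ and
\[
\eta\in I:=\big[1/\sqrt5,\,5/8\big].
\]

\step{Step 3: The free boundary condition.}
On $\{N=0\}$,
\[
|\nabla w^+|^2=\frac{4z^2(1-z)N_z^2+(1-t)N_\eta^2}{16t\,(1-z(1-t))}.
\]
So $|\nabla w^+|^2-5$ has the sign of $Q$, where
\[
z^2Q:=\frac{z^2(1-z)(1+3t-4zd)^2}t+(1-t)\big[(10-3z-z^2M)^2+80z\big]-80 .
\]
The equation $N=0$ can be written in either of the forms
\[
(10-3z)(1-t)=8-4z+2z^2d,\qquad10(1-t)=8-z(1+3t)+2z^2d .
\]
We use the first in the term $(1-t)(10-3z)^2$, and the second in the term $80z(1-t)$. The terms of order $1$ and $z$ cancel, and we are left with
\[
Q=4-24t+(20+10z)d-(1-t)M(20-6z-z^2M)+\frac{(1-z)(1+3t-4zd)^2}t .
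\]
Since $z^2\le z$ and $0\le4zd\le1+3t$, it follows that
\begin{equation}\label{eq:Q}
Q\le(1-z)Q_0+zQ_1,
\end{equation}
where
\begin{align*}
Q_0&=4-24t+20d-20(1-t)M+\frac{(1+3t)^2}t\\
&=-\frac52-\frac{25}2\eta^2+\frac{60}{1+\eta}-\frac{20}\eta+\frac1{\eta^2},\\
Q_1&=4-24t+30d-(1-t)M(14-M).
\end{align*}

On $I$ we have $0.85\le M\le\frac43$, hence $M(14-M)\ge11$. Together with $d\le\frac3{10}$, this gives $Q_1\le2-13t\le-\frac35$. The function $Q_0$ is increasing on $I$, because
\[
\eta^2Q_0'=20-25\eta^3-\frac{60\eta^2}{(1+\eta)^2}-\frac2\eta\ge20-6.11-8.88-4.48>0.
\]
Moreover, $Q_0(\frac12)=-\frac{13}8$ and $Q_0(\frac58)=0.100\ldots<\frac15$.

If $\eta\le\frac12$, then \eqref{eq:Q} gives $Q<0$ at once. If $\eta\ge\frac12$, then $N=0$ and $d\ge0$ force $z\ge\frac{2(5t-1)}{1+3t}\ge\frac27$, and so
\[
Q\le\frac57\cdot\frac15-\frac27\cdot\frac35<0 .
\]

\step{Step 4: Comparison with the cone.}
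We have $w^+(0)=\frac12$. At any other point of $\{U\ge0\}$, \eqref{eq:Usph} shows that $5t\ge1$. Since $\sqrt{1-z}\le1-\frac z2-\frac{z^2}8$ and $(1-z)^{-1/2}\ge1+\frac z2$, comparing \eqref{eq:Usph} with \eqref{eq:N} gives $w^+>U$.

For large $r$ in $\mathcal C$, the same comparison gives
\[
w^+-U=\frac{z^{3/2}}{4\eta(1+\eta)}+z^{5/2}F(z,\eta),
\]
with $F$ smooth up to $z=0$. Both $r^2z$ and $\eta$ are smooth functions of $(r^{-2},\omega)$, equal to $1$ and $\omega$ when $r^{-2}=0$. This proves \eqref{eq:wasym}.
\end{proof}

\subsection{Improving the decay}
The functions $w^\pm$ approach the cone at the rate $r^{-3}$, which is too slow for Section~\ref{sec:5}. We now change the rate to $r^{-\alpha}$.

\begin{prop}\label{prop:W}
After multiplying $\psi$ by a positive constant, there are $R_0\ge1$, a strict supersolution $W^+\in C^\infty(\R^7)$, and a strict subsolution $W^-\in C^\infty(\R^7)$, such that
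\[
W^-\prec U\prec W^+\quad\text{in }\R^7,\qquad W^\pm=U\pm\psi\quad\text{for }r\ge R_0 .
\]
In particular, $W^-(0)<0<W^+(0)$.
\end{prop}

\begin{proof}
Set $w^\pm=-\infty$ where they have not been defined. By their formulas and \eqref{eq:Nneg}, they are continuous with values in $[-\infty,\infty)$, and they tend to $-\infty$ as $r\to\infty$ in $\{\omega\le0.42\}$. For $0<\delta\le1$, let
\[
w_\delta^\pm=w^\pm\pm\delta(1+r^2)^{-2},\qquad h^\pm=\pm(w_\delta^\pm-U).
\]
Note that $\Delta(1+r^2)^{-2}<0$ in $\R^7$.

By \eqref{eq:psi3}, \eqref{eq:wasym} and Lemma~\ref{lem:jacobi}, there are $R,C_0,\eps_0>0$, independent of $\delta$, such that $h=h^+,h^-,\psi$ satisfy, in $\mathcal C\cap\{r\ge R\}$,
\begin{equation}\label{eq:good}
h>0,\quad\Delta h<0,\quad|\nabla h|\le C_0\frac hr,\quad\text{and}\quad\cB h\le-\eps_0\frac hr\ \text{ if }|\omega-\omega_0|\le\eps_0 .
\end{equation}
Let $m:(0,\infty)\to(0,1]$ be smooth and concave, with $m(s)=s$ for $s\le\frac12$ and $m(s)=1$ for $s\ge2$. The function $(h_1,h_2)\mapsto h_1m(h_2/h_1)$ is concave, nondecreasing in each variable, and homogeneous of degree one. By the chain rule and Euler's identity, for every $A>0$ the functions
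\[
k^\pm=h^\pm\,m(A\psi/h^\pm)
\]
satisfy \eqref{eq:good} with the same constants. Also, $k^\pm\le h^\pm\le Cr^{-3}$.

On $\{U\pm k^\pm=0\}$ we therefore have $|\omega-\omega_0|\le Cr^{-4}$. If $R$ is large, independently of $\delta$ and $A$, then \eqref{eq:B} gives on this set
\[
\pm\big(|\nabla(U\pm k^\pm)|^2-5\big)\le-\eps_0\frac{k^\pm}r+C_0^2\Big(\frac{k^\pm}r\Big)^2<0,
\]
and the gradient does not vanish. Thus $U+k^+$ is a strict supersolution and $U-k^-$ is a strict subsolution in $\mathcal C\cap\{r\ge R\}$. We also take $R$ so large that $w_\delta^\pm$ and $U\pm k^\pm$ are negative where $r\ge R$ and $\omega\le0.42$.

By Lemmas~\ref{lem:sub} and~\ref{lem:super} and compactness, we can fix $\delta$ so that $w_\delta^+$ and $w_\delta^-$ are a strict supersolution and a strict subsolution in $\overline{B_{2R}}$. Then we fix $A$ so that $A\psi\ge2h^\pm$ in $\mathcal C\cap\{R\le r\le2R\}$. The formulas $w_\delta^\pm$ in $B_{2R}$, and $U\pm k^\pm$ in $\{r>R,\ \omega>\frac25\}$, now agree on the overlap and define functions $\widetilde W^\pm$. Since $\alpha>3$, we have $\widetilde W^\pm=U\pm A\psi$ for large $r$. By construction, $\widetilde W^+>U$ on $\{U\ge0\}$, and $\widetilde W^-<U$ on $\{\widetilde W^-\ge0\}$.

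Finally, $Z^\pm=\{\widetilde W^\pm\ge0\}$ is closed in $\R^7$, and $\widetilde W^\pm$ is smooth in a neighborhood of it. Choose $V^\pm\in C^\infty(\R^7)$ that is negative off $Z^\pm$ and equals $U\pm A\psi$ for large $r$. Choose a cutoff $\chi^\pm$, supported in that neighborhood and equal to $1$ near $Z^\pm$. Then $W^\pm=\chi^\pm\widetilde W^\pm+(1-\chi^\pm)V^\pm$ has all the required properties.
\end{proof}

\section{Barriers around the cone: dimension eight}\label{sec:5}

Points of $\R^8$ are written $(x,y)\in\R^7\times\R$, and we keep the notation $r=|x|$. Let
\[
\kappa=\frac1{1+\gamma},\qquad p=\frac{1+\alpha}{1+\gamma}.
\]
By \eqref{eq:exponents}, we can fix $\theta\in(0,1)$ with
\begin{equation}\label{eq:theta}
\theta<\alpha-\gamma-p .
\end{equation}
Let $\tilde\phi\in C^\infty(\R^7)$ vanish near the origin and equal $\phi$ for $r\ge1$. For $K,L\ge1$, we set
\[
\rho=(L^2+r^2+y^2)^{1/2},\qquad\lambda=K\rho^\kappa,
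\]
and we define the smooth functions
\begin{equation}\label{eq:Phi}
\Phi_L^\pm(x,y)=\lambda W^\pm(x/\lambda)+(y\pm\rho^{-\theta})\lambda^{-\gamma}\tilde\phi(x/\lambda).
\end{equation}
Our boundary data will come from
\[
G(x,y)=U(x)+\sgn(y)\min\{|y|\phi(x),|y|^\kappa\},
\]
where the minimum is understood as $|y|^\kappa$ at $x=0$. This function is nondecreasing in $y$, and locally Lipschitz in $\R^8\setminus\{0\}$.

\begin{prop}\label{prop:Phi}
There are $K,L_0\ge1$ such that, for all $L\ge L_0$, $\Phi_L^+$ is a strict supersolution in $\R^8$, $\Phi_L^-$ is a strict subsolution in $\R^8$, and
\[
\Phi_L^-\prec G\prec\Phi_L^+\quad\text{in }\R^8 .
\]
\end{prop}

\begin{proof}
We split $\R^8$ into the outer region $\{r\ge R_1\lambda\}$ and the inner region $\{r\le R_1\lambda\}$. We choose $R_1\ge R_0$ first, then $K$, and then $L_0$. The constants $c,C$ do not depend on these three parameters.

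\step{Step 1: The free boundary condition in the outer region.}
Here $\Phi_L^\pm=U+h$, with
\begin{equation}\label{eq:outer}
h=y\phi\pm\big(\lambda^{1+\alpha}\psi+\rho^{-\theta}\phi\big).
\end{equation}
Let $\delta=\lambda/r\le1/R_1$. Since $\max\{1,r,|y|\}\le\rho\le\lambda^{1+\gamma}$, we have
\begin{equation}\label{eq:hsmall}
\frac{|h|}r+|\nabla h|\le C\big(\rho\,r^{-1-\gamma}+\delta^{1+\alpha}\big)\le C\delta^{1+\gamma}.
\end{equation}
So, for $R_1$ large, $x\in\mathcal C$ wherever $\Phi_L^\pm\ge0$. On $\{\Phi_L^\pm=0\}$ we have $\nabla\Phi_L^\pm\ne0$ and
\[
|U|/r+|\omega-\omega_0|\le C\delta^{1+\gamma}.
\]
By Lemma~\ref{lem:jacobi} and homogeneity, on this set
\[
|\cB\phi|\le C\delta^{1+\gamma}r^{-1-\gamma},\qquad\cB\psi\le-cr^{-1-\alpha}.
\]

The identity \eqref{eq:B} remains valid in $\R^8$, and $\cB(y\phi)=y\cB\phi$. Since $x\cdot\nabla U=U$, for any exponent $s$ and any function $k$ we have
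\[
\cB(\rho^sk)=\rho^s\big(\cB k+2s\,kU\rho^{-2}\big).
\]
Using $\rho\ge r$, we obtain on $\{\Phi_L^\pm=0\}$ that
\[
|\cB(y\phi)|+|\cB(\rho^{-\theta}\phi)|\le C\delta^{2+2\gamma},\qquad
\cB(\lambda^{1+\alpha}\psi)\le-c\delta^{1+\alpha}+C\delta^{2+\alpha+\gamma}.
\]
Together with \eqref{eq:B} and \eqref{eq:hsmall}, this yields
\[
\pm\big(|\nabla\Phi_L^\pm|^2-5\big)\le-c\delta^{1+\alpha}+C\delta^{2+2\gamma}.
\]
Since $\alpha<1+2\gamma$, the right-hand side is negative for $R_1$ large.

We also have $|y|\phi\le CR_1^{-\gamma}|y|^\kappa$, because $r\ge R_1|y|^\kappa$. So for $R_1$ large, $G=U+y\phi$ in the outer region, and $\Phi_L^-<G<\Phi_L^+$ there. We now fix $R_1$.

\step{Step 2: The Laplacian in the outer region.}
For $x\in\mathcal C$, the function $U+y\phi$ is harmonic. It is therefore enough to show that
\begin{equation}\label{eq:lap}
K^{1+\alpha}\Delta(\rho^p\psi)+\Delta(\rho^{-\theta}\phi)<0\quad\text{for }x\in\mathcal C.
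\end{equation}
Using $x\cdot\nabla\phi=-\gamma\phi$, we compute
\[
\Delta(\rho^{-\theta}\phi)=-\theta\rho^{-\theta-2}\phi\Big(8-2\gamma-(\theta+2)\frac{r^2+y^2}{\rho^2}\Big)\le-c\rho^{-\theta-\gamma-2}.
\]
Similarly,
\[
\Delta(\rho^p\psi)\le-c\rho^pr^{-\alpha-2}+C\rho^{p-2}r^{-\alpha}\le C\rho^{p-\alpha-2}.
\]
The last inequality holds because the middle expression is negative unless $r$ is comparable to $\rho$. By \eqref{eq:theta} and $\rho\ge L$, we get \eqref{eq:lap} once $L$ is large in terms of $K$.

\step{Step 3: The inner region.}
Fix $X_\circ=(x_\circ,y_\circ)$ in the inner region, and let $\lambda_\circ,\rho_\circ$ be the values of $\lambda,\rho$ there. For $Y=(Y',Y_8)\in\R^7\times\R$,
\[
\frac{\Phi_L^\pm(X_\circ+\lambda_\circ Y)}{\lambda_\circ}=\ell\,\big(W^\pm+s\tilde\phi\big)\Big(\frac{x_\circ/\lambda_\circ+Y'}\ell\Big),
\]
where
\[
\ell=\frac\lambda{\lambda_\circ},\qquad s=\frac{y\pm\rho^{-\theta}}{K^{1+\gamma}\rho}
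\]
are evaluated at $X_\circ+\lambda_\circ Y$.

Assume $KL^{\kappa-1}\le1$. At $Y=0$ we have $\ell=1$ and $|s|\le2/K$. The first and second $Y$-derivatives of $\ell$ and $s$ there are bounded by $C\lambda_\circ/\rho_\circ\le CKL^{\kappa-1}$. Hence the value, gradient and Hessian at $Y=0$ of the rescaled function differ from those of $W^\pm(x_\circ/\lambda_\circ+Y')$ by at most
\[
C(R_1)\big(K^{-1}+KL^{\kappa-1}\big).
\]
In addition, $|G(X_\circ)/\lambda_\circ-U(x_\circ/\lambda_\circ)|\le1/K$.

The point $x_\circ/\lambda_\circ$ lies in the compact set $\overline{B_{R_1}}$, on which the strict inequalities of Proposition~\ref{prop:W} are stable. So all the claims hold at $X_\circ$ if we take $K$ large, and then $L_0$ large.
\end{proof}

From now on, $K$ and $L_0$ are fixed.

\section{Existence of a non-flat graphical solution}\label{sec:6}

We first find a monotone minimizer between the barriers, by minimizing in cylinders as in \cite{DeS09}.

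\begin{prop}\label{prop:exist}
There is a global minimizer $u$ in $\R^8$, nondecreasing in $y$, with
\begin{equation}\label{eq:trap}
(\Phi_{L_0}^-)_+\le u\le(\Phi_{L_0}^+)_+ .
\end{equation}
\end{prop}

\begin{proof}
Fix $R>0$, and let $B_R$ be the ball in $\R^7$. Since $W^-(0)<0<W^+(0)$ and $\tilde\phi$ vanishes near the origin,
\begin{equation}\label{eq:infty}
\Phi_L^\pm(x,y)\to\pm\infty\quad\text{as }L+|y|\to\infty,\quad\text{uniformly for }x\in\overline{B_R}.
\end{equation}
So there is $M>0$ such that $\Phi_L^-<M$ in $\overline{B_R}\times\R$ for all $L\ge L_0$. Let $g=\min\{G_+,M\}$. Choose $H\ge R$ so that, for $x\in\overline{B_R}$, we have $g=0$ if $y\le-H$ and $g=M$ if $y\ge H$.

Let $D=B_R\times(-H,H)$. The set of minimizers in $D$ with boundary data $g$ is weakly compact in $H^1(D)$, and its elements take values in $[0,M]$. Let $w$ be one with least integral.

Extend $w$ to $B_R\times\R$ by $0$ below $D$ and by $M$ above $D$. For $\tau>0$, let $w_\tau(x,y)=w(x,y+\tau)$. Since $g$ is nondecreasing in $y$, the function $\min\{w,w_\tau\}$ is a competitor for $w$ in $D$, and $\max\{w,w_\tau\}$ is a competitor for $w_\tau$ in $D-\tau\be_8$. By \eqref{eq:lattice}, applied in $B_R\times(-H-\tau,H)$, both are minimizers. The choice of $w$ then forces $w\le w_\tau$.

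By Proposition~\ref{prop:Phi}, for every $L\ge L_0$ we have $g<\Phi_L^+$ on $\supp(g|_{\partial D})$, and $\Phi_L^-<g$ on $\partial D\cap\{\Phi_L^-\ge0\}$. Also, $\supp(\Phi_L^-)_+=\{\Phi_L^-\ge0\}$. In view of \eqref{eq:infty}, Lemma~\ref{lem:slide} applies to the families $(\Phi_L^\pm)_+$ with parameter $L$. Hence $w$ satisfies \eqref{eq:trap} in $D$. We conclude by letting $R\to\infty$ along a subsequence.
\end{proof}

The barriers alone do not show that the free boundary of $u$ meets every vertical line. To see this, we identify the limits of
\[
u_{R,t}(x,y)=\frac1R\,u(Rx,\,tR^{1+\gamma}+Ry),\qquad t\in\R,
\]
as $R\to\infty$. They are the leaves of the foliation in \cite{DJS22}. We derive the properties we need directly.

\begin{lem}\label{lem:leaves}
For each $t\in\R$, the functions $u_{R,t}$ converge locally uniformly in $\R^8$, as $R\to\infty$, to a function $w_t=w_t(x)$. Moreover:
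\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item $w_0=U_+$, and $w_{\ell^{1+\gamma}t}(x)=\ell\,w_t(x/\ell)$ for all $\ell>0$.
\item If $s<t$, then $w_s\le w_t$ and $\supp w_s\subset\{w_t>0\}$.
\item There is $C_1$ such that, for $r>C_1|t|^\kappa$,
\begin{equation}\label{eq:leaf}
\big(U+t\phi-C_1|t|^p\psi\big)_+\le w_t\le\big(U+t\phi+C_1|t|^p\psi\big)_+ .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cM_t$ be the set of global minimizers $w$ in $\R^7$ such that, for some $C$,
\[
(U+t\phi-C\psi)_+\le w\le(U+t\phi+C\psi)_+\quad\text{for }r\ge C.
\]

\step{Step 1: Ordering and uniqueness.}
Let $s<t$, $w\in\cM_s$ and $w'\in\cM_t$. Since $\alpha>\gamma$, on every large sphere $\partial B_R$ we have
\[
U+s\phi+C\psi<U+t\phi-C\psi .
\]
For fixed $R$, this persists if the left-hand side is translated by a small vector $e$. By Lemma~\ref{lem:order}, $w(\cdot+e)\le w'$ in $B_R$ for all small $e$. As $R$ is arbitrarily large,
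\begin{equation}\label{eq:strictorder}
w\le w'\qquad\text{and}\qquad\supp w\subset\{w'>0\}.
\end{equation}

The dilation $w\mapsto\ell w(\cdot/\ell)$ maps $\cM_t$ to $\cM_{\ell^{1+\gamma}t}$. If $t\ne0$ and $w,w'\in\cM_t$, we apply \eqref{eq:strictorder} to $w$ and to dilations of $w'$ with $\ell^{1+\gamma}t\downarrow t$. This gives $w\le w'$. By symmetry, $\cM_t$ has at most one element.

\step{Step 2: Convergence.}
The minimizer $u$ vanishes somewhere by \eqref{eq:trap}, so it is globally Lipschitz. At the point $(Rx,tR^{1+\gamma}+Ry)$ we have $\lambda/R\to K|t|^\kappa$. Formula \eqref{eq:outer} is valid wherever $r\ge R_0\lambda$. By \eqref{eq:trap}, the family $u_{R,t}$ is therefore precompact, and every limit $v(x,y)$ satisfies the bounds in \eqref{eq:leaf} for all $y$, with $C_1=\max\{R_0K,K^{1+\alpha}\}$. Also, $v$ is a Lipschitz global minimizer, nondecreasing in $y$.

If $t=0$, these bounds say that $v=U_+$, and so $U_+\in\cM_0$. If $t\ne0$, the two limits of $v(\cdot,y)$ as $y\to\pm\infty$ belong to $\cM_t$. By Step 1 they coincide, so $v$ is independent of $y$ and is the unique element of $\cM_t$. Properties (i)--(iii) follow.
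\end{proof}

We are ready to prove the main result:

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u$ be as in Proposition~\ref{prop:exist}, and define
\[
f(x)=\inf\{y:u(x,y)>0\},\qquad f_\infty(x)=\inf\{t:w_t(x)>0\},
\]
a priori with values in $[-\infty,\infty]$. By monotonicity and continuity of $u$, we have $\{u>0\}=\{y>f(x)\}$.

\step{Step 1: The function $f_\infty$.}
We have $w_0(0)=0$ and $0\in\supp w_0$. Lemma~\ref{lem:leaves}(ii) then gives $w_1(0)>0$ and $0\notin\supp w_{-1}$. By the scaling in Lemma~\ref{lem:leaves}(i), $f_\infty$ is finite everywhere and homogeneous of degree $1+\gamma$. Using Lemma~\ref{lem:leaves}(ii) again,
\begin{equation}\label{eq:dich}
\begin{aligned}
t>f_\infty(x)&\quad\Longrightarrow\quad w_t>0\text{ near }x,\\
t<f_\infty(x)&\quad\Longrightarrow\quad w_t=0\text{ near }x.
\end{aligned}
\end{equation}
In particular, $f_\infty$ is continuous. Applying \eqref{eq:leaf} with $|t|$ small, we see that $f_\infty<0$ in $\{U>0\}=\{b<2a\}$, and $f_\infty>0$ in $\{U<0\}=\{b>2a\}$.

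\step{Step 2: The graph is entire.}
Let $R_j\to\infty$ and $x_j\to x$. If $t>f_\infty(x)$, then $u_{R_j,t}(x_j,0)>0$ for large $j$, by \eqref{eq:dich}. That is, $f(R_jx_j)<tR_j^{1+\gamma}$. If $t<f_\infty(x)$, then $u_{R_j,t}\to0$ uniformly near $(x,0)$. By nondegeneracy, $u_{R_j,t}(x_j,0)=0$ for large $j$, that is, $f(R_jx_j)\ge tR_j^{1+\gamma}$. Therefore
\[
R^{-1-\gamma}f(R\,\cdot)\to f_\infty\quad\text{locally uniformly in }\R^7 .
\]
It follows that $f$ is finite and bounded on every ball, and that it is not affine.

\step{Step 3: Conclusion.}
By Theorem~\ref{thm:DJ}, $f$ is real analytic. Hence $u/\sqrt5$ is a classical solution to \eqref{eq:op} and a global minimizer of \eqref{eq:J}. Lemma~\ref{lem:bounded} gives $\partial_yu>0$ in $\{u>0\}$. The first limit in \eqref{eq:asym} is the case $t=0$ of Lemma~\ref{lem:leaves}.
\end{proof}

And finally:

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
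For $n\le7$, combine Theorem~\ref{thm:nocont} with the equality $n^*_{\rm local}=6$ from \cite{OAI26}. For $n\ge8$, take $u(x_1,\dots,x_7,x_n)$, with $u$ as in Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{CFFS26}

\bibitem[AC81]{AC81} H. W. Alt, L. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981), 105--144.

\bibitem[BDG69]{BDG69} E. Bombieri, E. De Giorgi, E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969), 243--268.

\bibitem[CJK04]{CJK04} L. Caffarelli, D. Jerison, C. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004), 83--97.

\bibitem[CS05]{CS05} L. Caffarelli, S. Salsa, \emph{A Geometric Approach to Free Boundary Problems}, Graduate Studies in Mathematics 68, Amer. Math. Soc., 2005.

\bibitem[CFFS26]{CFFS26} H. Chan, X. Fern\'andez-Real, A. Figalli, J. Serra, \emph{Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional}, J. Amer. Math. Soc. (2026), doi:10.1090/jams/1074.

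\bibitem[DeS09]{DeS09} D. De Silva, \emph{Existence and regularity of monotone solutions to a free boundary problem}, Amer. J. Math. 131 (2009), 351--378.

\bibitem[DJ09]{DJ09} D. De Silva, D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009), 1--22.

\bibitem[DJ11]{DJ11} D. De Silva, D. Jerison, \emph{A gradient bound for free boundary graphs}, Comm. Pure Appl. Math. 64 (2011), 538--555.

\bibitem[DJS22]{DJS22} D. De Silva, D. Jerison, H. Shahgholian, \emph{Inhomogeneous global minimizers to the one-phase free boundary problem}, Comm. Partial Differential Equations 47 (2022), 1193--1216.

\bibitem[ELZ26]{ELZ26} N. Edelen, C. Li, J. J. Zhu, \emph{A Bernstein-type theorem for capillary graphs in a half-space}, Preprint arXiv:2606.01715.

\bibitem[ESV22]{ESV22} N. Edelen, L. Spolaor, B. Velichkov, \emph{A strong maximum principle for minimizers of the one-phase Bernoulli problem}, arXiv:2205.00401.

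\bibitem[EFY23]{EFY23} M. Engelstein, X. Fern\'andez-Real, H. Yu, \emph{Graphical solutions to one-phase free boundary problems}, J. Reine Angew. Math. 804 (2023), 155--195; arXiv:2212.08847.

\bibitem[Fer26]{Fer26} X. Fern\'andez-Real, \emph{Overview and recent progress on the classical Bernoulli free boundary problem}, Preprint arXiv:2611.26636.

\bibitem[FG24]{FG24} X. Fern\'andez-Real, F. Gruen, \emph{Continuity up to the boundary for minimizers of the one-phase Bernoulli problem}, arXiv:2408.10019.

\bibitem[FS26]{FS26} X. Fern\'andez-Real, J. Serra, \emph{The stability conjecture for the Bernoulli problem in dimension four}, Preprint arXiv:2609.05669.

\bibitem[FY23]{FY23} X. Fern\'andez-Real, H. Yu, \emph{Generic properties in free boundary problems}, arXiv:2308.13209.

\bibitem[FTW26]{FTW26} B. Firester, R. Tsiamis, Y. Wang, \emph{Area-minimizing capillary cones}, Preprint arXiv:2601.18794.

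\bibitem[Hon15]{Hon15} G. Hong, \emph{The singular homogeneous solutions to one phase free boundary problem}, Proc. Amer. Math. Soc. 143 (2015), 4009--4015.

\bibitem[JS15]{JS15} D. Jerison, O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015), 1240--1257.

\bibitem[KN77]{KN77} D. Kinderlehrer, L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 373--391.

\bibitem[LZ26]{LZ26} Z. Long, J. Zhou, \emph{Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem}, Preprint arXiv:2611.22799.

\bibitem[MY24]{MY24} C. Mooney, Y. Yang, \emph{The anisotropic Bernstein problem}, Invent. Math. 235 (2024), 211--232.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, Preprint, September 2026, \texttt{github.com/openai/math}.

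\bibitem[Sim89]{Sim89} L. Simon, \emph{Entire solutions of the minimal surface equation}, J. Differential Geom. 30 (1989), 643--688.

\bibitem[Vel23]{Vel23} B. Velichkov, \emph{Regularity of the One-Phase Free Boundaries}, Lecture Notes of the Unione Matematica Italiana 28, Springer, 2023.

\end{thebibliography}
\end{document}
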